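\documentclass{article}

\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm,enumerate}

\newcommand{\real}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\nul}{\operatorname{nul}}
\newcommand{\genus}{\operatorname{genus}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\makeatletter
\@addtoreset{claim}{theorem}
\makeatother
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

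\begin{document}

\title{Minimal hypersurfaces of large area for arbitrary metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that every closed Riemannian manifold of dimension $3\leq n+1\leq 7$ contains connected closed embedded minimal hypersurfaces of arbitrarily large area. In particular, the space of minimal hypersurfaces is never compact. We also prove that every closed Riemannian three-manifold contains connected closed embedded minimal surfaces of arbitrarily large genus and Morse index. The metric is only assumed to be smooth.
\end{abstract}

\section{Introduction}

The method of Lusternik and Schnirelmann produces critical values of a functional from the topology of its domain. For the area functional of a closed manifold these values are the $p$-widths, and they tend to infinity. F.C. Marques and A. Neves \cite{MN} used them to find infinitely many minimal hypersurfaces under positive Ricci curvature, and A. Song \cite{Song1} did so for every metric. However, a width is attained by a disjoint union of hypersurfaces with multiplicities, so its growth does not force any connected minimal hypersurface to be large. N.S. Aiex \cite{Aiex} proved that $\text{area}+\text{index}$ is nevertheless unbounded if the metric is analytic and has positive Ricci curvature.

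In this paper we remove both hypotheses and show that the area alone is unbounded. \emph{Every closed Riemannian manifold of dimension $3\leq n+1\leq 7$ contains connected closed embedded minimal hypersurfaces of arbitrarily large area} (Theorem \ref{area}). In dimension three we also treat the index. \emph{Every closed Riemannian three-manifold contains connected closed embedded minimal surfaces $\Gamma_k$ with}
\begin{equation*}
\ind(\Gamma_k)\to\infty,\qquad \genus(\Gamma_k)\to\infty,\qquad \genus(\Gamma_k)\geq\kappa\,\text{area}(\Gamma_k)^3
\end{equation*}
\emph{for some $\kappa>0$} (Theorem \ref{index}). We do not prove that the index is unbounded in dimensions $4$ to $7$, nor that area and index always diverge along the same sequence.

Unbounded area was known under positive Ricci curvature by X. Zhou's multiplicity one theorem \cite{Zhou}, and for bumpy metrics by O. Chodosh and C. Mantoulidis \cite{CM2}. Y. Li \cite{Li} obtained large area and index together for bumpy metrics. In dimension three, large genus was known for bumpy metrics and under positive Ricci curvature \cite{CM1}. The closest work to ours is by J. Stevens and A. Sun \cite{StS}. They proved that the area is unbounded unless there is a Cantor set of stable minimal hypersurfaces around each of which the area oscillates. This covers all analytic metrics. They gave an example with such a Cantor set and left that case open. We use their results and settle the remaining case.

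The difficulty is that higher multiplicity does occur at degenerate stable hypersurfaces, as Z. Wang and X. Zhou showed \cite{WZ}. We do not exclude it. Instead we show that a $p$-parameter min-max construction which produces only such hypersurfaces needs at least $p$ sheets. To do so we perturb each very degenerate local maximum of the area into an interval of minimal leaves, and we use an Allen--Cahn energy whose layers have a thickness adapted to the leaves. The sheets then separate, and each contributes at most one to index plus nullity. After attaching long cylinders as in \cite{Song1}, there are sweepouts cheaper than $p$ such sheets, so a new minimal hypersurface must appear.

Section 2 fixes notation and states the results that we quote. Section 3 constructs new minimal hypersurfaces in a thin foliated region. Section 4 contains the proofs of the two main theorems.

\section{Preliminaries}

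Throughout, $(M,g)$ is a closed connected smooth Riemannian manifold of dimension $3\leq n+1\leq 7$. Minimal hypersurfaces are smooth, closed and embedded. We write $|\Gamma|$, $\ind(\Gamma)$ and $\nul(\Gamma)$ for area, index and nullity.

\medskip
\noindent\textbf{Minimal Hypersurfaces}

For a connected minimal hypersurface $\Gamma$, let $\tilde\Gamma$ be $\Gamma$ if it is two-sided, and its two-sided double cover otherwise. We call $\Gamma$ \emph{degenerate stable} if the first Jacobi eigenvalue of $\tilde\Gamma$ is zero.

\begin{definition}
A \emph{configuration} is a measure $V=\sum_k m_k\mathcal{H}^n|_{\Gamma_k}$, where the $m_k$ are positive integers and the \emph{components} $\Gamma_k$ are finitely many disjoint connected minimal hypersurfaces. It is \emph{$q$-stable} if, given any $q+1$ disjoint open sets, its support is stable in at least one of them.
\end{definition}

\begin{theorem}[\cite{SchS,Sharp}]\label{compactness}
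\begin{enumerate}[(i)]
\item Let $V_i$ be $q$-stable configurations of bounded mass for smooth metrics $g_i$. Suppose that $g_i\to g$ in $C^3$ near a compact set containing their supports. Then a subsequence converges to a configuration for $g$, and the supports converge in Hausdorff distance.
\item If connected $g$-minimal hypersurfaces of bounded area and index converge to $m\Gamma$, then either $m=1$ and the convergence is smooth, or $\Gamma$ is degenerate stable. In particular, a limit of degenerate stable hypersurfaces of bounded area is degenerate stable.
\end{enumerate}
\end{theorem}

\begin{remark}
Part (i) is usually stated with an index bound. Its proof uses that bound only through $q$-stability, and uses the convergence of the metrics only through the compactness theorem of \cite{SchS}, for which $C^3$ suffices.
\end{remark}

\begin{theorem}[{\cite{SW}, \cite[Theorem 4]{White}}]\label{maximum}
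If the support of a stationary integral $n$-varifold lies on one side of a connected two-sided minimal hypersurface $\Sigma$ and touches it, then $\Sigma$ is a connected component of the support.
\end{theorem}

A minimal hypersurface is \emph{contracting} on a side if a collar on that side is foliated by hypersurfaces whose mean curvature vector is non-zero and points towards it. It is \emph{non-monotonic} if it is not the central leaf of any local foliation such that the mean curvature of each leaf vanishes everywhere or nowhere, and the area of the leaves is weakly monotone on each side. For one-sided hypersurfaces these notions refer to the double cover.

\begin{theorem}[{\cite[Theorems 1.4 and 4.5]{StS}}]\label{stevens-sun}
Suppose that the connected minimal hypersurfaces of $(M,g)$ have uniformly bounded area. Then:
\begin{enumerate}[(i)]
\item $M$ contains a non-monotonic minimal hypersurface;
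\item $M$ contains no weak core, that is, no compact domain with non-empty minimal boundary, contracting on the inner side, whose interior contains no minimal hypersurface that is contracting on a side.
\end{enumerate}
\end{theorem}

A non-monotonic hypersurface is degenerate stable. Otherwise the graphs of small multiples of the first eigenfunction would form a foliation of the excluded kind.

\medskip
\noindent\textbf{Slabs}

\begin{definition}
Let $\Sigma^n$ be closed and connected and let $I$ be an interval. A \emph{slab} is $\Sigma\times I$ with a metric $\phi^2dt^2+g_t$ such that
\begin{equation*}
b:=\partial_t\log\sqrt{\det g_t}=c(t)\,\beta(x,t)
\end{equation*}
for some smooth functions $c$ and $\beta>0$. The positive function $\phi(x,t)$ is the \emph{lapse}. The \emph{leaves} are $\Sigma_t=\Sigma\times\{t\}$, and $f(t)=|\Sigma_t|$. The \emph{height} of a connected hypersurface $\Gamma$ is the length of the interval $t(\Gamma)$.
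\end{definition}

The mean curvature of $\Sigma_t$ is $b/\phi$, and $f'$ has the sign of $c$. If $\Gamma$ is a connected minimal hypersurface which is not a leaf, the strong maximum principle gives
\begin{equation}\label{signs}
c(t_-)>0>c(t_+),\qquad\text{where } t(\Gamma)=[t_-,t_+].
\end{equation}
On a minimal leaf, differentiating the mean curvature in $t$ gives
\begin{equation*}
-(\Delta+|A|^2+\mathrm{Ric}(\nu,\nu))\phi=c'\beta/\phi .
\end{equation*}
So the first Jacobi eigenvalue has the sign of $c'$. In particular,
\begin{equation}\label{leafindex}
\ind(\Sigma_t)+\nul(\Sigma_t)=\begin{cases}0&\text{if } c(t)=0<c'(t),\\ 1&\text{if } c(t)=0=c'(t).\end{cases}
\end{equation}

The next lemma is standard; compare \cite[Lemma 11]{Song1}.

\begin{lemma}\label{foliation}
Let $\Gamma$ be degenerate stable. A neighbourhood of $\Gamma$, or its double cover if $\Gamma$ is one-sided, is a slab with $\Sigma_0=\tilde\Gamma$ whose leaves have constant mean curvature. Every $C^{2,\alpha}$-small graph over $\tilde\Gamma$ with constant mean curvature is a leaf. Connected stable minimal hypersurfaces of bounded area that converge to $\Gamma$ are eventually leaves.
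\end{lemma}

\begin{proof}
Let $\phi_0>0$ span the kernel of the Jacobi operator, and let $H(v)$ be the mean curvature of the graph of $v$. The map $(v,h)\mapsto(H(v)-h,\int v\phi_0)$, with $h\in\real$, has invertible differential at the origin. The preimages $(v_t,h_t)$ of $(0,t)$ give a foliation, because $\partial_tv_t|_{t=0}$ is a positive multiple of $\phi_0$. Use its orthogonal trajectories as coordinates; then $b=h_t\phi$. For the last assertion, the curvature estimates of \cite{SchS} and embeddedness show that the hypersurfaces (or their lifts) are eventually small graphs.
\end{proof}

\medskip
\noindent\textbf{A Weighted Allen--Cahn Energy}

Let $W(s)=(1-s^2)^2/4$ on $[-2,2]$, extended to a smooth even function that is quadratic at infinity and convex outside $[-1,1]$. Put $T(s)=\tanh(s/\sqrt2)$. Then $T''=W'(T)$ and $(T')^2=2W(T)$. Let $\sigma=\int_\real (T')^2$. Given $\eps>0$ and a smooth positive function $\phi$ on $M$, called the \emph{weight}, define
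\begin{equation*}
e_{g,\phi}(u)=\frac1\sigma\Big(\frac{\eps\phi}{2}|\nabla u|^2+\frac{W(u)}{\eps\phi}\Big)\,d\mathrm{vol}_g,\qquad E_{g,\phi}(u)=\int_M e_{g,\phi}(u).
\end{equation*}
Critical points satisfy $|u|\leq1$ and $\eps^2\cL u=W'(u)$, where $\cL u=\phi\dive(\phi\nabla u)$. In a slab whose lapse equals the weight,
\begin{equation}\label{ode}
\cL v=v''+b\,v'\qquad\text{for functions } v=v(t).
\end{equation}
This identity is the reason for introducing the weight.

The usual warped product construction reduces this energy to the unweighted one. On $M\times S^1$ take the metric
\begin{equation*}
\hat g=\phi^{-2}g+\varrho^2\phi^{2n}d\vartheta^2,\qquad\varrho>0 .
\end{equation*}
Then $E_{\hat g,1}(u)=2\pi\varrho\,E_{g,\phi}(u)$ and $|\Gamma\times S^1|_{\hat g}=2\pi\varrho\,|\Gamma|_g$ for all functions $u$ and hypersurfaces $\Gamma$ of $M$. In both second variations, a non-zero Fourier mode in $\vartheta$ adds a positive term of order $\varrho^{-2}$. Hence stability in $O\subset M$ is equivalent to stability of the lift in $O\times S^1$. For small $\varrho$, a given minimal $\Gamma$ has the same index and nullity as $\Gamma\times S^1$.

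\begin{theorem}\label{limit}
Let $(g_j,\phi_j)\to(g,\phi)$ smoothly and $\eps_j\to0$. Let $u_j$ be critical points of $E_{g_j,\phi_j}$ with $\eps=\eps_j$, energy at most $\Lambda$ and index at most $q$. The following holds along a subsequence.
\begin{enumerate}[(i)]
\item The measures $e_{g_j,\phi_j}(u_j)$ converge to a $q$-stable configuration $V$. The difference of the two terms of the energy density tends to zero in $L^1$, and $|u_j|\to1$ locally uniformly off $\supp V$.
\item If $(g_j,\phi_j)=(g,\phi)$ and all components $\Gamma_k$ of $V$ have multiplicity one, then $\ind(u_j)+\nul(u_j)\leq\sum_k(\ind(\Gamma_k)+\nul(\Gamma_k))$ for large $j$.
\item If $n=2$, $(g_j,\phi_j)=(g,\phi)$, and $\phi=1$ near a component that is not degenerate stable, then that component has multiplicity one.
\end{enumerate}
\end{theorem}

\begin{proof}
For $\phi=1$, (i) is due to Hutchinson--Tonegawa \cite{HT}, Tonegawa--Wickramasekera \cite{TW} and Guaraco \cite{Gua}; the arguments are uniform under smooth convergence of the metric. In general, apply \cite{HT} to the lifts. Away from at most $q$ points of $M$, a subsequence is stable on small balls $O$, so the lifts are stable on $O\times S^1$. By \cite{TW} their limit is stable there, and smooth outside a set that is at most discrete, since $n+2\leq8$. That set is $S^1$-invariant, hence empty. Since stability on an open set passes to the limit, $V$ is $q$-stable. It is therefore stable on small punctured balls about the remaining points, which are removable by \cite{Wic}, as in \cite{Gua}.

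For $\phi=1$, (ii) is \cite[Theorem 5.11]{CM1}, which holds in every dimension. Apply it to the lifts with $\varrho$ small. If $V=0$, then $u_j=\pm1$ for large $j$ and both sides vanish. Part (iii) is \cite[Theorem 4.1]{CM1}, whose proof takes place in a tubular neighbourhood of the component.
\end{proof}

Critical points will come from the homological min-max theorem, applied to the class of $\mathbb{RP}^p$ in a quotient space. It was used for the Allen--Cahn energy by Gaspar and Guaraco \cite{GG}.

\begin{theorem}[{\cite{Vit}, \cite[Chapter 10]{Gho}}]\label{minmax}
Let $X$ be a Hilbert space with a linear isometric involution. Let $\cE\geq0$ be an invariant $C^2$ functional that satisfies the Palais--Smale condition and whose Hessians at critical points are compact perturbations of positive isomorphisms. Suppose that there is a continuous equivariant map from $S^p$ to $\{\cE\leq\Lambda\}$, and that $\cE\geq\Lambda+1$ on the fixed set. Then $\cE$ has a critical point with $\cE\leq\Lambda$ and $\ind\leq p\leq\ind+\nul$.
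\end{theorem}

The functional $E_{g,\phi}$ on $H^1(M)$, with the involution $u\mapsto-u$, satisfies the analytic hypotheses, and $E_{g,\phi}(0)\to\infty$ as $\eps\to0$.

\section{Minimal Hypersurfaces in a Slab}

The aim of this section is Theorem \ref{bulge}, which finds a minimal hypersurface that is not a leaf. We first show that such a hypersurface must have large area if it is thin and $b$ is very small along it.

\begin{lemma}\label{height}
Let $\Sigma\times I$ be a slab and $\Lambda>0$. There is $d_0>0$, depending only on $\Sigma$, $\Lambda$ and $C^2$ bounds for the metric and its inverse, with the following property. If $\Gamma$ is a connected minimal hypersurface of height $d>0$ with $|\Gamma|\leq\Lambda$ and $\sup_\Gamma|b|\leq\Lambda d^n$, then $d\geq d_0$.
\end{lemma}

\begin{proof}
The constants $C$ and $\kappa$ below have the same dependence as $d_0$. Assume that $d$ is small. Let $\tau=\phi|\nabla^\Gamma t|$ be the sine of the angle between $\Gamma$ and the leaves. The Lie derivative of the metric along $\partial_t$ has no mixed terms, so $\dive_\Gamma\partial_t=b+O(\tau^2)$. The first variation along $(t-t_-)\partial_t$, with $t_-=\min_\Gamma t$, gives
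\begin{equation}\label{tilt}
0=\int_\Gamma\tau^2+(t-t_-)\big(b+O(\tau^2)\big),\qquad\text{so}\qquad\int_\Gamma\tau^2\leq Cd^{n+1}.
\end{equation}

Divide $t(\Gamma)$ into $K$ intervals of length $r=d/K$, and let $J$ be one of them. As $\Gamma$ is connected, it contains a point $q$ lying over the midpoint of $J$. Take coordinates $x$ on $\Sigma$ centred at the projection of $q$, and put $Y=\sum x^i\partial_i$. Let $\chi(t)\in[0,1]$ be supported in $J$, equal to $1$ on its middle half, with $|\chi'|\leq C/r$. Let $\psi\in[0,1]$ be a fixed cutoff, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Define
\begin{equation*}
\Theta(\rho)=\rho^{-n}\int_\Gamma\chi(t)\,\psi(|x|/\rho).
\end{equation*}
The monotonicity formula gives $\Theta(r)\geq2\kappa>0$ and $|\Gamma\cap B_\rho(q)|\leq C\rho^n$.

Let $\rho\geq r$ be small. The support of $\chi\psi$ lies in $B_{C\rho}(q)$, and on it
\begin{gather*}
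\dive_\Gamma Y=n+O(\rho+\tau),\qquad \langle\nabla^\Gamma\chi,Y\rangle=O(\rho\tau/r),\\
\langle\nabla^\Gamma\psi(|x|/\rho),Y\rangle=(|x|/\rho)\,\psi'(|x|/\rho)+O(\tau).
\end{gather*}
The first variation along $\chi\psi Y$, the Cauchy--Schwarz inequality and \eqref{tilt} yield
\begin{equation*}
|\Theta'(\rho)|\leq\frac{C}{\rho^{n}}\int_{\Gamma\cap B_{C\rho}(q)}\Big(1+\frac\tau r\Big)\leq C+\frac{Cd^{(n+1)/2}}{r\rho^{n/2}}\leq C+\frac{CK^{n/2}d^{1/2}}{\rho}.
\end{equation*}
The last step uses $n\geq2$ and $\rho\geq r$.

Fix a small $\rho_0$ with $C\rho_0\leq\kappa/2$, and then fix $K>\Lambda/(\kappa\rho_0^n)$. If $d$ is so small that $r<\rho_0$ and $CK^{n/2}d^{1/2}\log(K/d)\leq\kappa/2$, then $\Theta(\rho_0)\geq\kappa$. Summing over the $K$ intervals gives $|\Gamma|\geq K\kappa\rho_0^n>\Lambda$, a contradiction.
\end{proof}

Next we replace the zeros of $c$ of high order by intervals of zeros. We say that a function \emph{does not change sign near} a point if it is non-negative, or non-positive, on a neighbourhood of that point.

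\begin{lemma}\label{flatten}
Let $\Sigma\times I$ be a slab with $I$ compact and $c\neq0$ on $\partial I$. Let $Z$ be the set of zeros of $c$ of order greater than $n$, and let $\eta>0$. There are a finite union $R\subset\operatorname{int}I$ of disjoint compact intervals, with $Z\subset\operatorname{int}R$, and a slab metric $\tilde g=\phi^2dt^2+e^{2w/n}g_t$, with $\tilde b=\tilde c\tilde\beta$, such that:
\begin{enumerate}[(i)]
\item $\|w\|_{C^{n+1}}<\eta$, and for $t\notin R$ we have $w=0$ and $\tilde c=c$;
\item every zero of $\tilde c$ in $R$ has infinite order, and $\tilde c$ does not change sign near it;
\item at each endpoint $e$ of $R$ we have $\tilde c(e)\neq0$, and the distance from $e$ to $\{\tilde c=0\}$ is attained in $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume $Z\neq\emptyset$ and fix a small $\ell>0$. Call a component of $I\setminus Z$ \emph{long} if it has length at least $\ell$. There are finitely many, and they include the two that meet $\partial I$.

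Let $z\in Z$ be an end of a long component, say the left end, and take $s>z$ very close to $z$. Then
\begin{equation*}
0<\lambda:=\max_{0\leq j\leq n}|c^{(j)}(s)|^{1/(n+1-j)}\leq C(s-z).
\end{equation*}
The function $y\mapsto\lambda^{-n-1}c(s+\lambda y)$ is bounded in $C^{n+1}([0,1])$ independently of $s$ and $z$. One of its derivatives of order at most $n$ has modulus $1$ at $y=0$. By Arzel\`a--Ascoli its supremum norm is bounded below, so it has no zero on some interval of definite length. Thus $[s,s+\lambda]$ contains a closed interval of length $\lambda/C$ on which $c\neq0$ and $|c^{(j)}|\leq C\lambda^{n+1-j}$. Call the middle third of this interval the \emph{transition} at $z$. We choose $s$ so that it lies within $\ell/3$ of $z$.

Obtain $R$ from $I$ by deleting, in each long component, the part between its two transitions, or between its transition and $\partial I$. A component $J$ of $R$ consists of two transitions and a central interval $J_0$ that meets $Z$. Moreover $|J|\leq C|J_0|$. Let $\chi$ be a smooth function that vanishes exactly on the central intervals, equals $1$ outside $R$, and satisfies $|\chi^{(j)}|\leq C\lambda^{-j}$ on each transition. Every point of $J$ is within $\mu=\min(|J|,\ell)$ of $Z$. Therefore
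\begin{equation*}
|((1-\chi)c)^{(j)}|\leq C\mu^{n+1-j}\quad\text{on } J,\qquad 0\leq j\leq n.
\end{equation*}

Put $D(x)=\int_J(1-\chi)b\,dt$ and $D_0=2\sup|D|$. Then $D$ and its derivatives are $O(|J|\mu^{n+1})$. Take bump functions $\xi_1,\xi_2\geq0$ of integral $1$, with $\|\xi_i\|_{C^n}\leq C|J|^{-n-1}$, each positive exactly on an open interval, and with disjoint supports inside $\operatorname{int}J_0$. On $\Sigma\times J$ set
\begin{equation*}
\tilde b=\chi b+(D+D_0)\xi_1-D_0\xi_2,\qquad\tilde c=\chi c+\xi_1-\xi_2,
\end{equation*}
omitting the bumps if $D\equiv0$. Elsewhere set $\tilde b=b$ and $\tilde c=c$. Then $\tilde b=\tilde c\tilde\beta$ for a smooth $\tilde\beta>0$, and $\int_J(\tilde b-b)\,dt=0$.

The difference $\tilde b-b$ and its $x$-derivatives are $O(\ell)$ in $C^n$. Hence $w=\int^t_{\min I}(\tilde b-b)$ satisfies (i) when $\ell$ is small. Property (ii) holds by construction. Property (iii) holds because each transition is the middle third of an interval without zeros of $c$.
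\end{proof}

We now rule out higher multiplicity by sliding the one-dimensional profile. The second case below is due to Guaraco, Marques and Neves \cite{GMN}, and we follow their argument. The first case is the one that needs the weight.

\begin{proposition}\label{one}
Let $V$ be as in Theorem \ref{limit}, with $(g_j,\phi_j)=(g,\phi)$, and let $\Gamma$ be a component. Suppose that a neighbourhood of $\Gamma$, or its double cover, is a slab with lapse $\phi$ and $\Sigma_0=\tilde\Gamma$. If $c$ does not change sign near $0$, or if $c'(0)>0$, then $\Gamma$ has multiplicity one.
\end{proposition}

\begin{proof}
We work in the slab and drop the index $j$. Fix a small $r$ such that $\{|t|\leq3r\}$ meets no other component. Replacing $u$ by $-u$ if necessary, we have $u\to-1$ uniformly on $\{r\leq t\leq3r\}$. There $\eps^2\cL(1+u)\geq1+u$, and comparison with a multiple of $\cosh((t-2r)/2\eps)$ gives $1+u\leq2e^{-r/2\eps}$ on $\Sigma_{2r}$.

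Let $T_s=T((s-t)/\eps)$ and $\Omega=\{|t|\leq2r\}$. If $\eta\geq e^{-r/4\eps}$, then $T_s+\eta>u$ on $\partial\Omega$ for all $s\geq-r$, and on all of $\Omega$ for large $s$. By \eqref{ode},
\begin{equation}\label{barrier}
\eps^2\cL T_s=W'(T_s)-\eps\,b\,T'((s-t)/\eps).
\end{equation}

\emph{Case 1: $c$ does not change sign near $0$.} Reversing $t$ at the outset, we may assume that $b\geq0$ on $\Omega$. Take $\eta=e^{-r/4\eps}$. The inequality $u\leq T_{-r}+\eta$ fails for small $\eps$, since otherwise $W(u)/\eps\to0$ near $\Sigma_0$ along a subsequence. So there is a least $s>-r$ with $u\leq T_s+\eta$ on $\Omega$, and equality holds at an interior point $q$. At $q$,
\begin{equation*}
0\leq\eps^2\cL(T_s-u)\leq W'(T_s)-W'(T_s+\eta).
\end{equation*}
Thus $W''\leq0$ somewhere between $T_s(q)$ and $u(q)$, which gives $|u(q)|\leq1/\sqrt3+\eta$. It follows that $t(q)\to0$ and $s\to0$.

The function $z=T_s+2\eta-u$ satisfies $z\geq\eta$, $z(q)=\eta$ and
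\begin{equation*}
\eps^2\cL z\leq2|T_s-u|=2|z-2\eta|\leq2z .
\end{equation*}
By the weak Harnack inequality at scale $\eps$ \cite[Theorem 8.18]{GT}, the average of $z$ on $B_{2\eps}(y)$ is at most $C\inf_{B_\eps(y)}z$. Along chains of balls starting at $q$ we obtain
\begin{equation*}
\int_{B_\rho(q)}z\leq C\eta\,e^{C\rho/\eps}.
\end{equation*}
For a small $\rho$ independent of $\eps$, the right-hand side is $o(\eps)$. Hence $(W(u)-W(T_s))/\eps\to0$ in $L^1(B_\rho(q))$. The measures $2W(T_s)(\sigma\eps\phi)^{-1}d\mathrm{vol}$ converge to $\mathcal H^n|_{\Sigma_0}$. The same measures with $u$ in place of $T_s$ converge to $V$. So the multiplicity is one.

\emph{Case 2: $c'(0)>0$.} For $s\geq0$ the term $-\eps bT'$ in \eqref{barrier} is at most $C_1\eps^2$ on $\Omega$. Take $\eta=2C_1\eps^2$, and let $s\geq0$ be least with $u\leq T_s+\eta$. If $s>0$, then at a contact point
\begin{equation*}
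W'(T_s+\eta)-W'(T_s)\leq-\eps\,b\,T'((s-t)/\eps).
\end{equation*}
This excludes $|T_s|\geq0.9$, where $W''>1$. So $|t-s|\leq C\eps$. The same inequality then gives $b\leq C\eps$, and hence $s\leq C\eps$. Arguing likewise from the other side, we find $1-|u|\leq Ce^{-|t|/\eps}+C\eps^2$ on $\Omega$.

A blow-up of $u$ at a point of $\Sigma_0$ is therefore $\pm1$ or a non-constant entire solution whose zero set lies between two horizontal hyperplanes. By Farina's theorem \cite{Far}, the latter is a translate of $\pm T$. By dominated convergence the multiplicity is at most one.
\end{proof}

\begin{definition}
A slab $U=\Sigma\times[a_0,a_1]$ is a \emph{bulge} if $c(a_0)=c(a_1)=0$ and there are $a_0<a_0'<a_1'<a_1$ such that $c>0$ on $(a_0,a_0']$, $c<0$ on $[a_1',a_1)$, and
\begin{equation*}
\min_{[a_0',a_1']}f>\max\{f(a_0),f(a_1)\}.
\end{equation*}
\end{definition}

\begin{theorem}\label{bulge}
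Let $U$ be a bulge. Suppose that $c$ has no zero of order at most $n$ at which it changes from positive to negative. Then the interior of $U$ contains a connected minimal hypersurface that is not a leaf.
\end{theorem}

\begin{proof}
Fix $\theta_0,\theta_1$ with $\max\{f(a_0),f(a_1)\}<\theta_0<\theta_1<\min_{[a_0',a_1']}f$. We begin by attaching long ends to $U$, an idea of Song \cite{Song1}.

Write $g_t=\exp(\frac2n\int_{a_0}^tb)\,\gamma_t$, so that all the $\gamma_t$ have the same volume element. Extend $\phi$, $\beta$ and $\gamma_t$ smoothly to $t\in\real$, keeping this property, so that they are locally constant in $t$ outside $[a_0-1,a_1+1]$. For a function $b_*$ on $\Sigma\times\real$ let
\begin{equation*}
g[b_*]=\phi^2dt^2+\exp\Big(\frac2n\int_{a_0}^tb_*\Big)\gamma_t .
\end{equation*}
Its leaves have mean curvature $b_*/\phi$. Let $c_\infty$ be $c$ extended by zero, and put $g_\infty=g[c_\infty\beta]$. This metric is $C^{1,1}$, is smooth off $\partial U$, and equals $g$ on $U$. Its leaves outside $U$ are minimal, with area $f(a_0)$ or $f(a_1)$.

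Let $L\geq3$, to be fixed later. Define smooth functions $b_i=c_i\beta_i$ on $\Sigma\times[a_0-L,a_1+L]$ as follows.
\begin{enumerate}[(a)]
\item On $[a_0',a_1']$ apply Lemma \ref{flatten} with $\eta=1/i$. Finitely many zeros remain outside $R$, all of order at most $n$. If $c$ changes sign at such a zero $t_0$, it goes from negative to positive. Make $t_0$ simple by adding a very small multiple of $(t-t_0)\xi(t)$, where $\xi\geq0$ is a bump function at $t_0$.
\item On $[a_0-L,a_0']$ take $\beta_i=\beta$. Choose $c_i$ equal to $c$ on $[a_0+1/i,a_0']$, positive on $(a_0-L,a_0']$, and proportional to $t-a_0+L$ near $a_0-L$. We require that $c_i\to c_\infty$ uniformly, with bounded derivative, and smoothly away from $a_0$.
\item On $[a_1',a_1+L]$ do the same with the opposite sign.
\end{enumerate}

The metrics $g_i=g[b_i]$ and the function $\phi$ extend smoothly by reflection to the double $N$ of $\Sigma\times[a_0-L,a_1+L]$. The $g_i$ are bounded in $C^2$. They converge to $g_\infty$ in $C^1$, and in $C^{n+1}$ on compact subsets of $\operatorname{int}U$.

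At each zero of $c_i$, either $c_i'>0$ or $c_i$ does not change sign nearby. The two leaves along which we doubled are strictly stable. For large $i$, all other minimal leaves have area greater than $\theta_1$.

\begin{claim}
There is $C_0$, independent of $L$ and $p$, such that for large $i$ and then small $\eps$ there is an odd continuous map $S^p\to H^1(N)$ on whose image $E_{g_i,\phi}\leq p\theta_0+C_0$.
\end{claim}

We adapt the polynomial sweepouts of \cite{Guth,GG,Song1}. Triangulate $\Sigma$ so finely that $|D\times\{t\}|<\theta_0$ for every $n$-simplex $D$ and every $t\in[a_0,a_1]$. Let $S\subset N$ consist of the two doubling leaves and, in both copies of $U$, of $\partial U$ and the walls $\partial D\times[a_0,a_1]$. For large $i$, every horizontal slice of every component of $N\setminus S$ has area less than $\theta_0$. On each component let $F=t+\text{const}$, with the constants chosen so that the ranges are disjoint.

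View $S^p$ as the unit sphere of real polynomials of degree at most $p$. Let $Z_P$ be the set of complex roots of $P\in S^p$, and let $d_S$ be the distance to $S$ in the metric $\phi^{-2}g_i$. Put
\begin{equation*}
v_P=\operatorname{sgn}(P\circ F)\,\min\{\dist(F,Z_P),d_S\},\qquad u_P=T(v_P/\eps).
\end{equation*}
The map $P\mapsto u_P$ is odd and continuous into $C^0(N)$, and $\phi|\nabla v_P|\leq1$. So the energy density of $u_P$ is at most
\begin{equation*}
\frac{2W(u_P)}{\sigma\eps\phi}\leq\frac{2}{\sigma\eps\phi}\Big(W\big(T(d_S/\eps)\big)+\sum_{z\in Z_P}W\big(T((F-\operatorname{Re}z)/\eps)\big)\Big).
\end{equation*}
Since $d\mathrm{vol}=\phi\,dt\,d\mathcal H^n$, each root contributes at most $\theta_0$ to the integral. For $s\leq1$ the set $\{d_S<s\}$ has volume at most $Cs$, with $C$ independent of $L$ and of large $i$. So for small $\eps$ the first term contributes at most a constant.

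Finally, apply the heat semigroup of $\cL$ for a short time. This makes the map continuous into $H^1$, does not increase the Dirichlet term, and changes $u_P$ uniformly little. The claim follows.

Fix $p$ so that $\Lambda:=p\theta_0+C_0<p\theta_1$. By the monotonicity formula we can then fix $L$ so that, for large $i$, no connected $g_i$-minimal hypersurface of area at most $\Lambda$ crosses any of the four ends of length $L$.

\begin{claim}
For large $i$, $(N,g_i)$ contains a connected $p$-stable minimal hypersurface $\Gamma_i$ of area at most $\Lambda$ that is not a leaf.
\end{claim}

Theorem \ref{minmax} gives critical points of $E_{g_i,\phi}$ with energy at most $\Lambda$ and $\ind\leq p\leq\ind+\nul$. Let $V_i$ be a limit configuration as $\eps\to0$. Suppose that all its components are leaves. They have multiplicity one by Proposition \ref{one}. By Theorem \ref{limit}(ii) and \eqref{leafindex}, at least $p$ of them are not strictly stable. Hence $V_i$ has mass at least $p\theta_1>\Lambda$, which is impossible. This proves the claim.

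It remains to let $i\to\infty$. Since $\Gamma_i$ crosses no end, it lies over an interval, and \eqref{signs} applies. The function $c_i$ never changes from positive to negative at a zero of finite order. So $t(\Gamma_i)$ contains a zero of infinite order, which lies in a copy of $[a_0',a_1']$. After a reflection we may therefore assume that $\Gamma_i\subset\Sigma\times(a_0-L,a_1+L)$.

The $b_i$ are bounded in $C^n$ near $\Sigma\times[a_0',a_1']$. So if the height $d_i$ of $\Gamma_i$ is small, then $|b_i|\leq Cd_i^n$ on $\Gamma_i$. By Lemma \ref{height}, the $d_i$ are bounded away from zero.

By Allard's compactness theorem and monotonicity, a subsequence of $\Gamma_i$ converges to a $g_\infty$-stationary integral varifold, with Hausdorff convergence of the supports. The limit support $\Gamma$ is connected and has positive height.

Suppose that $t_-=\min_\Gamma t\leq a_0$. Then $\Gamma$ touches the minimal leaf $\Sigma_{t_-}$ from above. In a closed collar above this leaf, $g_\infty$ agrees to first order with a smooth metric. So Theorem \ref{maximum} applies and gives $\Gamma=\Sigma_{t_-}$, a contradiction. In the same way, $\max_\Gamma t<a_1$. Thus $\Gamma\subset\operatorname{int}U$, and $\Gamma$ is a smooth embedded minimal hypersurface by Theorem \ref{compactness}(i).
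\end{proof}

\section{Applications}

We first combine Theorem \ref{bulge} with the results of Stevens and Sun.

\begin{theorem}\label{area}
Every closed Riemannian manifold of dimension $3\leq n+1\leq7$ contains connected closed embedded minimal hypersurfaces of arbitrarily large area. In particular, the space of its connected minimal hypersurfaces is non-compact.
\end{theorem}

\begin{proof}
Suppose that all connected minimal hypersurfaces have area at most $\Lambda$. Apply Lemma \ref{foliation} to the hypersurface given by Theorem \ref{stevens-sun}(i). After reversing $t$ if necessary, we obtain a slab whose part $\{t>0\}$ is embedded in $M$ and in which $c$ takes both signs on every interval $(0,\delta)$.

\begin{claim}
For small $\delta$, $c$ has no isolated zero in $(0,\delta)$ at which it changes from positive to negative.
\end{claim}

Otherwise there are such zeros $t_0$ arbitrarily close to $0$. The adjacent zeros $a_0<t_0<a_1$ are positive and tend to $0$ with $t_0$. The boundary of $\Sigma\times[a_0,a_1]$ is minimal and contracting on the inner side.

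A connected minimal hypersurface in the interior of this domain that is contracting on a side is stable and has area at most $\Lambda$. For small $t_0$ it is a leaf by Lemma \ref{foliation}, so it is $\Sigma_{t_0}$. But $\Sigma_{t_0}$ is not contracting on either side, since $f$ has a strict local maximum at $t_0$. The domain is thus a weak core, contrary to Theorem \ref{stevens-sun}(ii).

\begin{claim}
For every $\delta>0$, $\Sigma\times(0,\delta)$ contains a bulge.
\end{claim}

Choose $0<t_1<t_2<t_3<t_4<\delta$ at which $c$ has signs $-,+,-,+$. By Sard's theorem, $f$ has a regular value $\theta$ with
\begin{equation*}
\max\{f(t_2),f(t_3)\}<\theta<\max_{[t_2,t_3]}f .
\end{equation*}
Let $(a_0',a_1')\subset(t_2,t_3)$ be a component of $\{f>\theta\}$. Then $c(a_0')>0>c(a_1')$. Let $a_0$ be the last zero of $c$ before $a_0'$, and $a_1$ the first zero after $a_1'$. Both lie in $(t_1,t_4)$, and $f(a_0),f(a_1)<\theta$. This proves the claim.

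For small $\delta$, Theorem \ref{bulge} now gives a connected minimal hypersurface $\Gamma\subset\Sigma\times(0,\delta)$ of height $d\in(0,\delta)$. By \eqref{signs} and the first claim, $t(\Gamma)$ contains a zero of $c$ of infinite order. So $|b|\leq Cd^n$ on $\Gamma$, with $C$ independent of $\delta$. For small $\delta$ this contradicts Lemma \ref{height}.
\end{proof}

\begin{corollary}
Every closed three-manifold of positive scalar curvature contains a sequence of connected minimal surfaces whose areas and indices both tend to infinity.
\end{corollary}

\begin{proof}
In such a manifold an index bound implies an area bound \cite{CKM}. Apply this to the sequence given by Theorem \ref{area}.
\end{proof}

For analytic metrics this corollary is in \cite{StS}. We now turn to the index in an arbitrary three-manifold. Here degenerate stable surfaces may cross each other, and in general no single weight is adapted to all of them. The next lemma sorts the configurations into finitely many classes, each of which admits an adapted weight.

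\begin{lemma}\label{classes}
Let $n=2$, and suppose that the connected minimal surfaces of area at most $\Lambda$ have bounded index. Then the set $\cK$ of configurations of mass at most $\Lambda$ is a finite disjoint union of compact sets $\cK_j$ with the following property.

For each $j$ and $\delta>0$ there are a metric $g_j^\delta$, with $\|g^\delta_j-g\|_{C^3}<\delta$, and a weight $\phi_j^\delta$. If $\delta\to0$ along a sequence, and configurations $V_\delta$ for $g_j^\delta$ of mass at most $\Lambda$ converge to an element of $\cK_j$, then eventually each component $\Gamma$ of $V_\delta$ is of one of two types:
\begin{enumerate}[(a)]
\item near $\Gamma$ the pair $(g_j^\delta,\phi_j^\delta)$ is as in Proposition \ref{one}, and $c$ does not change sign near $0$;
\item near $\Gamma$ we have $g_j^\delta=g$ and $\phi_j^\delta=1$, and $\Gamma$ is not degenerate stable.
\end{enumerate}
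\end{lemma}

\begin{proof}
By Theorem \ref{compactness}, $\cK$ is compact. All minimal surfaces in this proof are connected and have area at most $\Lambda$.

Let $\Gamma$ be degenerate stable. Parametrise the foliation of Lemma \ref{foliation} by enclosed volume, and continue it as long as its leaves are minimal. These leaves are degenerate stable. By compactness and the uniqueness in that lemma, their union is a closed set $P$, possibly equal to $\Gamma$. We call $P$ the \emph{plateau} of $\Gamma$. There are two possibilities.
\begin{itemize}
\item $P$ has arbitrarily small neighbourhoods that are compact slabs, or quotients of compact slabs by an involution reversing $t$.
\item $P=M$ is the quotient of a slab $\Sigma\times\real$ with $c\equiv0$, by a group that acts on $t$ by isometries.
\end{itemize}
We call these neighbourhoods, and $M$ itself in the second case, \emph{bands}. The height of a surface in a band is that of a component of its preimage in the slab.

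Sliding the leaves and using the maximum principle shows that a minimal surface which misses one leaf of $P$ either misses $P$ or is a leaf of $P$. In particular, the plateaus of the components of one configuration are equal or disjoint.

For each $P$ fix a band $B^*$. By \eqref{signs} and Lemma \ref{height} there is $d=d(P)>0$ with the following two properties.
\begin{enumerate}[(1)]
\item If a minimal surface $\Gamma\subset B^*$ has height $h\in(0,2d]$, then $c'$ has no zero within distance $h$ of $t(\Gamma)$.
\item If $\Gamma$ is instead minimal for a slab metric $\tilde g$ that is $C^3$-close to $g$, then $\tilde c$ has no multiple zero within distance $h$ of $t(\Gamma)$.
\end{enumerate}
Indeed, otherwise $|b|\leq Ch^2$, respectively $|\tilde b|\leq Ch^2$, on $\Gamma$. In (1) we use that $c$ has a zero in $t(\Gamma)$.

Call a band $B\subset\operatorname{int}B^*$ about $P$ \emph{admissible} if each component of $B\setminus P$ has height less than $d/2$, and if for each boundary leaf $\Sigma_e$ we have $c(e)\neq0$ and $c'$ has a zero within $\dist(e,\{c=0\})$ of $e$. Arbitrarily small admissible bands exist. If zeros of $c$ accumulate at an end of $P$ from outside, take for $e$ the midpoint of a nearby component of $\{c\neq0\}$. If not, take any $e$ close to that end.

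Call a surface \emph{thin in $B$} if it lies in $B$ and has height less than $d$. Let $B$ be admissible. By (1) and \eqref{signs}, a minimal surface in $B^*$ of height at most $2d$ does not meet $\partial B$. If it lies in $B$, then it is a leaf or misses $P$, so its height is less than $d/2$. Hence the configurations having a component that is thin in $B$ form an open and closed subset of $\cK$. The intersection of these subsets over all admissible $B$ consists of the configurations that contain a leaf of $P$. Therefore all elements of a connected component $\mathcal C$ of $\cK$ have the same plateaus $P_1,\dots,P_m$.

\begin{claim}
There are disjoint admissible bands $B_l\supset P_l$ such that every configuration in a neighbourhood of $\mathcal C$ satisfies:
\begin{enumerate}
\item[$(*)$] each component is thin in some $B_l$ or misses all of them, and each degenerate stable component is a leaf of some $B_l$.
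\end{enumerate}
\end{claim}

Suppose that bands $B^k$ shrink to $P_l$, and that components $\Gamma_k$ of elements of $\mathcal C$ meet $B^k$ without being thin in it. A subsequence converges to a component of an element of $\mathcal C$ which meets $P_l$, and hence is a leaf of $P_l$. Then $\Gamma_k$ lies in $B^*$ and has small height. It therefore misses $\partial B^k$ and is thin in $B^k$, a contradiction. So $(*)$ holds on $\mathcal C$ for small bands. It is an open condition by Hausdorff convergence, Theorem \ref{compactness}(ii) and Lemma \ref{foliation}. This proves the claim.

A connected component of a compact metric space has a basis of open and closed neighbourhoods. We thus obtain a finite partition of $\cK$ into compact sets $\cK_j$, on each of which $(*)$ holds for a fixed family of bands.

Fix $j$. Define $g_j^\delta$ by applying Lemma \ref{flatten} in each of its bands. In a quotient by an involution, $c$ is odd and $0\in Z$; we make the construction on $\{t\geq0\}$, with $w=0$ at $t=0$, and extend it by symmetry. If $P=M$, we take $R=\real$ and $w=0$. Enlarge $R$ by very short intervals about the finitely many double zeros of $c$ outside it. Now the zeros of $\tilde c$ in $R$ are exactly its multiple zeros, $\tilde c$ does not change sign near them, and Lemma \ref{flatten}(iii) still holds.

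Let $\mathcal R\subset M$ be the union of the leaves over $R$ in all these bands. Let $\phi_j^\delta$ equal the lapse near the minimal leaves in $\mathcal R$, and equal $1$ outside $\mathcal R$.

Suppose that $V_\delta\to V\in\cK_j$. By $(*)$ and Hausdorff convergence, for small $\delta$ each component $\Gamma$ of $V_\delta$ is thin in a band or misses all the bands.

Assume first that $\Gamma$ meets $\mathcal R$ and is not a leaf. By \eqref{signs}, $t(\Gamma)$ contains a zero of $\tilde c$. Either this zero lies in $R$, or $t(\Gamma)$ contains an endpoint of $R$ and Lemma \ref{flatten}(iii) applies. In both cases (2) is violated. So a component that meets $\mathcal R$ is a leaf, and it has type (a).

The other components are $g$-minimal. If some were degenerate stable for arbitrarily small $\delta$, they would subconverge to a degenerate stable component of $V$. By $(*)$ and Lemma \ref{foliation} they would eventually be leaves over multiple zeros of $c$, and these lie in $\mathcal R$. Hence the other components have type (b).
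\end{proof}

By the genus of a non-orientable surface we mean the genus of its orientable double cover. For connected minimal surfaces in a closed three-manifold there is $C=C(M,g)$ such that
\begin{align}
\ind(\Gamma)+\nul(\Gamma)&\leq C\,(|\Gamma|+\genus(\Gamma)),\label{EM}\\
\genus(\Gamma)&\leq C\,|\Gamma|\,(1+\ind(\Gamma)).\label{Song}
\end{align}
The first inequality is due to Ejiri and Micallef \cite[\S4]{EM}, and the second to Song \cite{Song2}.

\begin{theorem}\label{index}
Let $(M^3,g)$ be a closed Riemannian manifold. There are $\kappa>0$ and connected closed embedded minimal surfaces $\Gamma_k\subset M$ such that $\ind(\Gamma_k)\to\infty$, $\genus(\Gamma_k)\to\infty$ and $\genus(\Gamma_k)\geq\kappa|\Gamma_k|^3$.
\end{theorem}

\begin{proof}
If some sequence of connected minimal surfaces has bounded area and unbounded index, we conclude by \eqref{EM}. So we may assume that Lemma \ref{classes} applies for every $\Lambda$.

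By \cite[\S4]{GG} there is $C_0$ such that, for every $p$ and small $\eps$, some odd continuous map $S^p\to H^1(M)$ has $E_{g,1}\leq C_0p^{1/3}$ on its image. Fix a large $p$, and apply Lemma \ref{classes} with $\Lambda=C_0p^{1/3}+1$. We construct a functional that selects the metric and weight of the appropriate class.

Smooth functions separate measures, and the $\cK_j$ are compact. So there is a smooth map $\zeta:M\to\real^k$ for which the compact sets
\begin{equation*}
A_j=\Big\{\int\zeta\,dV:\ V\in\cK_j\Big\}
\end{equation*}
are disjoint. Take smooth functions $\chi_j:\real^k\to[0,1]$ with disjoint compact supports and $\chi_j=1$ near $A_j$. Fix a point $y_0$ outside these supports. For $\delta>0$ and $y\in\real^k$ put
\begin{gather*}
g_y=g+\sum_j\chi_j(y)(g_j^\delta-g),\qquad\phi_y=1+\sum_j\chi_j(y)(\phi_j^\delta-1),\\
m(u,y)=\int\zeta\,e_{g_y,\phi_y}(u).
\end{gather*}
On $H^1(M)\times\real^k$, with the involution $(u,y)\mapsto(-u,y)$, define
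\begin{equation*}
\cE(u,y)=E_{g_y,\phi_y}(u)+Q(y-m(u,y)),\qquad Q(z)=\alpha\big(\sqrt{1+|z|^2}-1\big).
\end{equation*}
Here $\alpha>0$ is independent of $\delta$ and $\eps$, and is so small that $\alpha|\zeta|\leq1/2$ and $\alpha(|y_0|+\Lambda\sup|\zeta|)\leq1$. The map from \cite{GG}, paired with $y_0$, then takes values in $\{\cE\leq\Lambda\}$.

Let $\lambda=\nabla Q(y-m(u,y))$ and $a=1-\lambda\cdot\zeta\in[1/2,3/2]$. Since $n=2$, we have $a\,e_{g_y,\phi_y}=e_{ag_y,\sqrt a\phi_y}$. Hence
\begin{equation}\label{frozen}
d\cE=d\big(E_{ag_y,\sqrt a\phi_y}(u)\big)+\lambda\cdot dy,
\end{equation}
where $a$ is held fixed in the first differential. Along a Palais--Smale sequence $y$ and $\lambda$ subconverge, so the Palais--Smale condition follows from that of the weighted energy. The Hessian of $\cE$ differs from that of the weighted energy by terms of finite rank. For small $\eps$, Theorem \ref{minmax} therefore gives a critical point $(u,y)$ with $\cE\leq\Lambda$ and $\ind\leq p\leq\ind+\nul$.

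\begin{claim}
There are $j$ and a sequence $\delta\to0$ with the following property. For each $\delta$, along a sequence $\eps\to0$, the functions $u$ are critical points of $E_{g_j^\delta,\phi_j^\delta}$ with energy at most $\Lambda$ and $\ind(u)\leq p\leq\ind(u)+\nul(u)$. Their limit configurations $V_\delta$ converge to an element of $\cK_j$.
\end{claim}

By \eqref{frozen}, $u$ is critical for $E_{ag_y,\sqrt a\phi_y}$. Its index is at most $p+k$, since the two Hessians in $u$ agree on the kernel of $\partial_um$.

Fix $\delta$ and let $\eps\to0$. Along a subsequence $(y,\lambda)\to(y_\delta,\lambda_\delta)$. Theorem \ref{limit}(i) gives a $(p+k)$-stable configuration $V_\delta$ for the metric $(1-\lambda_\delta\cdot\zeta)g_{y_\delta}$. The $y$-component of \eqref{frozen} reads
\begin{equation}\label{multiplier}
\lambda=-\partial_yE_{ag_y,\sqrt a\phi_y}(u).
\end{equation}
Differentiating $g_y$ contributes at most $C\delta$, with $C$ independent of $\delta$. Differentiating $\phi_y$ gives the difference of the two terms of the energy density, integrated against a function bounded independently of $\eps$. This tends to zero with $\eps$. So $|\lambda_\delta|\leq C\delta$. Consequently $|y_\delta-\int\zeta\,dV_\delta|\leq C\delta$, and $V_\delta$ has mass at most $\Lambda+C\delta$.

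By Theorem \ref{compactness}(i), along a sequence $\delta\to0$ the $V_\delta$ converge to an element of some $\cK_j$. Then $\dist(y_\delta,A_j)\to0$. For small $\delta$ and then small $\eps$, we therefore have $\chi_j=1$ near $y$, and \eqref{multiplier} gives $\lambda=0$. In the local coordinates $(u,z)$, with $z=y-m$, the functional $\cE$ is $E_{g_j^\delta,\phi_j^\delta}(u)+Q(z)$. Since $Q$ has a non-degenerate minimum at $z=0$, the claim follows.

Fix a small $\delta$ in this sequence. Each component of $V_\delta$ has type (a) or (b) of Lemma \ref{classes}. All components have multiplicity one, by Proposition \ref{one} and Theorem \ref{limit}(iii). So Theorem \ref{limit}(ii) gives
\begin{equation*}
p\leq\sum_\Gamma\big(\ind(\Gamma)+\nul(\Gamma)\big),\qquad\sum_\Gamma|\Gamma|\leq\Lambda,
\end{equation*}
where the sums run over the components of $V_\delta$.

By monotonicity there are at most $C(M,g)\Lambda$ components. By \eqref{leafindex}, those of type (a) contribute at most one each. For large $p$, those of type (b) thus contribute at least $p/2$, and they are minimal for $g$. One of them, say $\Gamma_p$, satisfies
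\begin{equation*}
\ind(\Gamma_p)+\nul(\Gamma_p)\geq\frac{p}{2\Lambda}\,|\Gamma_p| .
\end{equation*}
By \eqref{EM}, $\genus(\Gamma_p)\geq\kappa'p^{2/3}|\Gamma_p|$ for large $p$, with $\kappa'>0$ independent of $p$. The areas $|\Gamma_p|$ are bounded below, so the genus tends to infinity. By \eqref{Song} the index does too. Finally, $|\Gamma_p|\leq C_0p^{1/3}+1$ gives $\genus(\Gamma_p)\geq\kappa|\Gamma_p|^3$.
\end{proof}

\begin{remark}
The extension of Theorem \ref{index} to higher dimensions is left open. The proof uses $n=2$ in Theorem \ref{limit}(iii) and in \eqref{EM} and \eqref{Song}. It also uses that a multiple zero at which $c$ changes sign has order greater than $n$, which can fail for $n\geq3$.
\end{remark}

\end{document}
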